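\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fb}{\mathfrak b}\newcommand{\Fc}{\mathfrak c}\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}\newcommand{\Fj}{\mathfrak j}\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fn}{\mathfrak n}\newcommand{\Fp}{\mathfrak p}\newcommand{\Fq}{\mathfrak q}
\newcommand{\Fs}{\mathfrak s}\newcommand{\Ft}{\mathfrak t}\newcommand{\Fz}{\mathfrak z}
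\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\EP}{\mathrm{EP}}\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\ad}{\mathrm{ad}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\eu}{\mathrm{eu}}\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}

\title[Multiplicity formula]{The Euler--Poincar\'e Multiplicity Formula for $p$-adic Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the Euler--Poincar\'e characteristic of a $p$-adic spherical pair, for every representation of finite length, in terms of the regular germs of the character. The spherical subgroup may be any reductive one, or any Whittaker induction along an even $\SL_2$. In particular all multiplicities are finite. Our formula has the support and the measure conjectured by Wan, but different coefficients. We show by two examples that his conjecture is false as stated, and we prove it for symmetric pairs and stable characters.
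\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a $p$-adic field, $G$ a connected reductive group over $F$, $H\subset G$ a connected spherical subgroup, and $\chi$ a character of $H(F)$. A smooth representation $\pi$ of $G(F)$ has a multiplicity
$$m(\pi,\chi)=\dim\Hom_{H(F)}(\pi,\chi).$$
For the orthogonal Gan--Gross--Prasad model and tempered $\pi$, Waldspurger \cite{W10,W12} wrote this number as an integral of regular germs of the character $\theta_\pi$. Prasad \cite{P} predicted that, for arbitrary $\pi$ of finite length, the integral computes an Euler--Poincar\'e characteristic $\EP(\pi,\chi)$. Wan \cite{Wan} then defined a geometric multiplicity $m_{geom}(\pi,\chi)$ for general spherical pairs. His Conjecture 6.4 says that it equals $m(\pi,\chi)$ for supercuspidal and for certain tempered $\pi$. His Conjecture 6.5 says that it equals $\EP(\pi,\chi)$ for every $\pi$ of finite length. (We use the numbering of the arXiv version.)

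The evidence so far concerns particular families. Theorem 1.2 of \cite{Wan} matches $m_{geom}$ with the known formulas for the Whittaker, Gan--Gross--Prasad, Ginzburg--Rallis, Galois and Shalika models. The real analogue for $K$-types is proved for $\GL_n(\mathbb R)$ and complex groups in \cite{Wan}, and in general in \cite{Wan21}. Beuzart-Plessis and Wan \cite{BW} proved a formula for supercuspidal representations of Whittaker inductions of coregular symmetric pairs, and for discrete series when the pair is tempered. The Euler--Poincar\'e formula is known in the group case \cite{SS,Bez}, for Whittaker and Gan--Gross--Prasad models \cite{P,Ch}, and for the linear and Galois models of $\GL_n$ \cite{Ya}. The finiteness of $m(\pi,\chi)$ is known for symmetric pairs \cite{Del} and for a large class of other pairs \cite{SV}, and it implies the finiteness of the higher Ext groups \cite{AS}. We know of no earlier proof of finiteness for all reductive spherical subgroups.

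In this paper we give one argument that treats all pairs and all representations, with no condition on $p$.

\subsection{Main results}
We assume that $H=H_0\ltimes N$ is reductive ($N=1$), or is the Whittaker induction of a reductive spherical pair $(M,H_0)$ along an even $\SL_2$; see Section \ref{sec sph}. This covers all the models listed above. Let $A$ be the maximal split torus of $Z_G\cap H$. Let $\pi$ be a representation of finite length on which $A(F)$ acts by $\chi$, and put
$$\EP(\pi,\chi)=\sum_i(-1)^i\dim H_i\big(H(F)/A(F),\pi\otimes\chi^{-1}\big).$$
These homology groups are dual to the Ext groups of \cite{P,Wan}.

Let $\CS(G,H)$ be Wan's set of semisimple conjugacy classes, with his measure $dt$ (Section \ref{sec support}). For $t$ in this set, $G_t$ is quasi-split and the pair $(G_t,H_t)$ is minimal. In Section \ref{sec const} we attach a number $a_\CO(G_t,H_t)$ to each regular nilpotent orbit $\CO$ of $\Fg_t$. It is a finite alternating sum of integrals over $\CO$, indexed by simplices of a building.

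\begin{thm}\label{main}
The groups $H_i(H(F)/A(F),\pi\otimes\chi^{-1})$ are finite dimensional, and
\begin{equation}\label{formula}
\EP(\pi,\chi)=\pv\int_{\CS(G,H)}D^H(t)\,\chi(t)^{-1}\sum_{\CO\in Nil_{reg}(\Fg_t)}a_\CO(G_t,H_t)\,c_{\pi,\CO}(t)\,dt .
\end{equation}
The principal value, defined in Section \ref{sec support}, always exists. If $\pi$ is supercuspidal, both sides equal $m(\pi,\chi)$.
\end{thm}

Wan's $m_{geom}$ is the same integral with other coefficients. He spreads a total weight $d(M_t,H_{0,t},F)/c(M_t,H_{0,t},F)$ evenly over a set $\CN(G_t,H_t,\xi)$ of regular nilpotent orbits. Our next theorem compares the two choices. Let $\Sigma=\Xi+\Fh^\perp\subset\Fg$, where $\Xi$ represents $\chi|_{N(F)}$. For a generic semisimple $Y\in\Fg$, let $n(Y)$ be the number of $H(F)$-orbits in the intersection of $\Sigma$ with the $G(F)$-orbit of $Y$, weighted by the inverse orders of the stabilizers (Section \ref{sec coeff}).

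\begin{thm}\label{main coeff}
In (1) and (2), assume that $G$ is quasi-split and $(G,H)$ is minimal.
\begin{enumerate}
\item For generic $Y$, the number $n(Y)$ is given by the Lie algebra analogue \eqref{count} of \eqref{formula}. These identities determine the $a_\CO(G,H)$ by induction on $\dim G$.
\item The sum $\nu(G,H)=\sum_\CO a_\CO(G,H)$ is positive. It equals $n(Y)$ for every generic $Y$ in the Lie algebra of a Borel subgroup defined over $F$. If the little Weyl group of $M/H_0$ is all of $W_M$, then $\nu(G,H)=d(M,H_0,F)/c(M,H_0,F)$.
\item For any pair $(G,H)$, if $\theta_\pi$ is stable, then the regular germs of $\theta_\pi$ at $t$ have a common value $c_\pi(t)$, and
$$\EP(\pi,\chi)=\int_{\CS(G,H)}D^H(t)\,\chi(t)^{-1}\,\nu(G_t,H_t)\,c_\pi(t)\,dt.$$
This integral converges absolutely.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor sym}
If $(M,H_0)$ is symmetric and $\theta_\pi$ is stable, then $\EP(\pi,\chi)=m_{geom}(\pi,\chi)$, where Wan's average of regular germs is read as their common value. If $G$ is a product of general linear groups over division algebras, this applies to every $\pi$.
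\end{cor}

In general both the set of orbits and the total weight in \cite{Wan} have to be changed.

\begin{thm}\label{main counter}
Conjectures 6.4 and 6.5 of \cite{Wan} are false.
\begin{enumerate}
\item Let $p$ be odd and $(G,H)=(\SL_3,\SO_3)$ with $\SO_3$ split. There are supercuspidal representations $\pi,\pi'$ with $m(\pi,1)>m(\pi',1)=0$ and $m_{geom}(\pi,1)=m_{geom}(\pi',1)$. If the residue field has order $q\equiv2\pmod 3$, no other choice of the set $\CN(G,H,1)$ repairs the formula.
\item Let $(G,H)=(\mathrm U_3,\mathrm{SU}_2)$ with $\mathrm{SU}_2$ anisotropic. Every principal series $\pi$ has $m(\pi,1)=\EP(\pi,1)=1$ and $m_{geom}(\pi,1)=3$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not prove that the higher homology vanishes for non-cuspidal tempered $\pi$. Such a statement would be needed to replace $\EP$ by $m$ in \eqref{formula} for those representations. We make no claim for archimedean fields, or for the Whittaker inductions allowed in \cite{Wan} that do not come from an even $\SL_2$.
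\end{rmk}

The proof uses no trace formula. Let $\CZ$ be the set of nilpotent elements of $\Sigma$. At high frequency, the crossed product $C_c^\infty(\CZ)\rtimes H(F)$ acts on $\pi$. Since $H$ is spherical, the points of $\CZ$ are unstable, so the building of $H_0$ gives a finite projective resolution of the module $C_c^\infty(\CZ)$. This resolution computes the homology of $\pi$. Its Euler class does not depend on any choice, and this independence yields both the semisimple descent and the homogeneity behind \eqref{formula}.

Several ingredients are borrowed. The operator calculus goes back to Howe \cite{Ho}, and is a $p$-adic counterpart of that in \cite{NV}. We pass to twisted Jacquet modules as in Rodier and M\oe glin--Waldspurger \cite{MW}. Our Euler classes are Hattori--Stallings ranks (see \cite[Chapter IX]{Br}), and they generalize the Euler--Poincar\'e functions of \cite{Ko,SS}. The use of homogeneity to isolate regular germs comes from \cite{W10,B15}. The support and the measure in \eqref{formula}, and the idea of reading the coefficients from orbits in $\Sigma$, are due to Wan.

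Section 2 fixes notation, and Section 3 describes the support and the principal value. Euler classes are introduced in Section 4 and the numbers $a_\CO$ in Section 5. The three theorems are proved in Sections 6, 7 and 8.

\section{Preliminary}
\subsection{Notation}
Fix a uniformizer $\varpi$ with $|\varpi|=q^{-1}$, a nontrivial character $\psi$ of $F$, and a nondegenerate invariant symmetric form $\la\,,\ra$ on $\Fg$. Gothic letters denote $F$-points of Lie algebras. We write $gY$ for $\Ad(g)Y$, $G_t$ for the neutral component of the centralizer of $t$, and $\CB$ for the flag variety of $G$. Haar measures on a group and on its Lie algebra correspond under $\exp$. The probability Haar measure on a compact group $K$ is $e_K$. We put $D^H(t)=|\det(1-\Ad\, t\mid\Fh/\Fh_t)|$, and similarly in the Lie algebra.

Throughout, $r$ is a large integer and $\hbar=\varpi^{2r}$. Two sequences indexed by $r$ are identified when they agree for $r\gg0$. For $\phi\in C_c^\infty(\Fg)$ put
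$$\check\phi_r(W)=\int_\Fg\phi(\hbar Y)\,\psi(-\la Y,W\ra)\,dY,$$
with the self-dual measure. There are lattices $L'\subset L$, independent of $r$, such that $\check\phi_r$ is supported in $\hbar L$ and invariant under $\hbar L'$.

\subsection{Germ expansion}
Each adjoint orbit carries its Liouville measure, normalized by $\psi$. We call it $\mu_\CO$ for a nilpotent orbit $\CO$, and $\mu_Y$ for the orbit of a regular semisimple $Y$. Multiplication by $\varpi^2$ preserves $\CO$ and multiplies $\mu_\CO$-volumes by $q^{-\dim\CO}$. For a finite combination $\mu$ of these measures, put $\hat\mu(X)=\int\psi(\la Y,X\ra)d\mu(Y)$. We use the following facts; see \cite{HC} and \cite[Sections 3.4, 4.5, 4.7]{B15}.

\begin{itemize}
\item[(G1)] $\theta_\pi$ and $\hat\mu$ are locally integrable functions. If $t$ is semisimple and $X\in\Fg_t$ has small eigenvalues, then $\theta_\pi(te^X)=\sum_\CO c_{\pi,\CO}(t)\hat\mu_\CO(X)$, where $\CO$ runs over the nilpotent orbits of $\Fg_t$. The function $\hat\mu$ has a similar expansion at each semisimple $X_0$, with coefficients $c_{\mu,\CO}(X_0)$.
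\item[(G2)] The $\hat\mu_\CO$ are linearly independent near $0$. The Shalika germs $\Gamma_\CO(Y)=c_{\mu_Y,\CO}(0)$ are locally constant and linearly independent.
\end{itemize}

A stable function is invariant near $t$ under the $F$-points of the adjoint group of $G_t$, which permute the regular nilpotent orbits transitively. By (G2), its regular germs at $t$ are all equal. We write $c_\pi(t)$ or $c_\mu(X)$ for their common value.

\begin{itemize}
\item[(G3)] Let $T_0$ be a maximal torus of a Borel subgroup $B_0$ defined over $F$. Let $Y\in\Ft_0$ be regular, and let $\mu_0$ be the sum of the $\mu_\CO$ with $\CO$ regular. Then $\hat\mu_0$ and $\hat\mu_Y$ are parabolically induced from the functions $1$ and $\psi(\la Y,\cdot\ra)$ on $\Ft_0$. They are stable, and they vanish near every semisimple element that is not conjugate into $\Ft_0$. Moreover $c_{\mu_0}>0$ on $\Ft_0$, and $\Gamma_\CO(Y)=1$ for regular $\CO$.
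\end{itemize}

\subsection{Spherical subgroup}\label{sec sph}
Fix a homomorphism $\SL_2\to G$, possibly trivial. Let $\lambda$ be its diagonal cocharacter and $\Fg=\bigoplus\Fg(i)$ the associated grading. We assume that only even $i$ occur. Let $\Xi\in\Fg(-2)$ and $\Xi^+\in\Fg(2)$ be the standard nilpotent elements. Let $P=MN$ be the parabolic subgroup with $\Fm=\Fg(0)$ and $\Fn=\bigoplus_{i>0}\Fg(i)$. Then $\Fg(2)$ generates $\Fn$, and $M\Xi$ is open in $\Fg(-2)$.

Let $H_0\subset M$ be a connected reductive spherical subgroup that centralizes the $\SL_2$, and put $H=H_0N$. This is a spherical subgroup of $G$. It is unimodular, because each $\Fg(i)$ is a self-dual $H_0$-module. The linear form $\la\Xi,\cdot\ra$ on $\Fh$ is $H$-invariant and vanishes on $\Fh_0$. We require $\chi(e^X)=\psi(\la\Xi,X\ra)$ for $X\in\Fn$.

Put $Z=(Z_G\cap H)^\circ=(Z_M\cap H_0)^\circ$ and $\Fh^\flat=\Fh/\Fz$. Sphericity gives $\dim\Fh^\flat\ge\dim\CB$, and the pair is called \emph{minimal} when equality holds. By a theorem of Brion and Vinberg, a spherical subgroup has finitely many orbits on the flag variety (see \cite{Kn95}).

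\begin{lem}
If $t\in H_0(F)$ or $t\in\Fh_0$ is semisimple, then $(G_t,H_t)$ is again a pair of the above kind, with the same $\SL_2$.
\end{lem}
\begin{proof}
The fixed locus of $t$ in the flag variety of $M$ is a union of flag varieties of $M_t$. At a fixed point $x$, the tangent space of $(H_0x)^t$ is $(\Fh_0x)^t=\Fh_{0,t}x$. So $H_{0,t}$ has finitely many orbits on $(H_0x)^t$, and hence it is spherical in $M_t$.
\end{proof}

Let $\Fh^\perp$ be the orthogonal of $\Fh$, let $\Sigma=\Xi+\Fh^\perp$, and let $\Fs$ be the centralizer of $\Xi^+$ in $\Fh^\perp$. The Slodowy slice theorem \cite[Lemma 2.1]{GG} for $\Xi+\Fp$ shows that the action map
\begin{equation}\label{slice}
N\times(\Xi+\Fs)\longrightarrow\Sigma
\end{equation}
is an isomorphism. Let $\CZ$ be the set of nilpotent elements of $\Sigma$. The maps $\kappa_u=u^2\Ad\,\lambda(u)$ preserve $\Sigma$ and $\CZ$, fix $\Xi$, commute with $H_0$, and act on $\Fs$ with positive weights. We put
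$$\gamma=\lambda(\varpi),\qquad\kappa=\varpi^2\Ad\,\gamma,\qquad\delta=|\det(\Ad\,\gamma\mid\Fn)|.$$

For reductive $H$, the next lemma also follows from Knop's work \cite{Kn90}.

\begin{lem}\label{unstable}
If $s\in\Fs$ and $\Xi+s\in\CZ$, then $0$ lies in the closure of $H_0(F)s$.
\end{lem}
\begin{proof}
By Kempf's rational Hilbert--Mumford theorem \cite[Corollary 4.3]{Ke}, it suffices to show that $f(s)=0$ for every $H_0$-invariant polynomial $f$ on $\Fs$ that is $\kappa_u$-homogeneous of positive degree. We may work over $\bar F$. By \eqref{slice}, $f$ extends to an $H$-invariant function on $\Sigma$. Extend it further to a polynomial on $\Fg$.

Let $\Phi:T^*\CB\to\Fg$ be the Springer map, and let $\Lambda=\Phi^{-1}(\Sigma)$. Over an $H$-orbit in $\CB$, the Liouville form of $\Lambda$ is pulled back from a $1$-form on the orbit. That $1$-form lifts to the invariant form $\la\Xi,\cdot\ra$ on $H$, which is closed. There are finitely many orbits, so every irreducible component of $\Lambda$ is isotropic.

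The ideal of $\Sigma$ is generated by the functions $Y\mapsto\la Y-\Xi,X\ra$ with $X\in\Fh$. Their Poisson brackets with $f$ vanish on $\Sigma$, by invariance. Since $\Phi$ is Poisson, the Hamiltonian vector field of $f\circ\Phi$ preserves an ideal defining $\Lambda$. In characteristic $0$ it is therefore tangent to each component \cite{Se}. By isotropy, $f\circ\Phi$ is constant on each component. Thus $f$ takes finitely many values on $\CZ=\Phi(\Lambda)$. As $\CZ$ is stable under all $\kappa_u$, these values are $0$.
\end{proof}

\section{The support of the geometric multiplicity}\label{sec support}
For $k\in\mathbb Z$, let $\Omega_k=\Omega_k(G,H)$ be the set of $X\in\Fh^\flat$ such that all eigenvalues of $\ad\,X$ on $\Fg$ have absolute value at most $q^{-2k}$. It is open, closed, $H(F)$-invariant and stable under translation by $\Fn$. Also $\Omega_{k+1}=\varpi^2\Omega_k$.

Put $J=H(F)/A(F)$ and $J_0=H_0(F)/A(F)$. We realize their Lie algebras as $H$-stable, respectively $H_0$-stable, subspaces of $\Fh$. Let $\CC$ be the set of semisimple conjugacy classes of $J_0$. Let $\mathrm{cl}:J\to\CC$ send $h_0n$ to the class of the semisimple part of $h_0$.

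For semisimple $t\in J_0$, we use the same letter for a lift to $H_0(F)$. Put $J_t=H_t(F)/A(F)$. It has finite index in the product $J_t^+$ of $N_t(F)$ and the centralizer of $t$ in $J_0$. Put $Z_t=(Z_{G_t}\cap H)^\circ$, and let $\bar\Fz_t$ be the Lie algebra of $Z_t/A$. Choose a $J_t^+$-stable decomposition $\Fj_t=\bar\Fz_t\oplus\Fh_t^\flat$ of the Lie algebra of $J_t$.

A \emph{chart} at $t$ is a set $\Omega=\Omega'\times\Omega_k(G_t,H_t)$, where $k$ is large and $\Omega'$ is a $J_t^+$-stable compact open subset of a small neighborhood of $0$ in $\bar\Fz_t$. By Harish-Chandra descent (see \cite[Section 3]{W10}), conjugation gives an open embedding
\begin{equation}\label{HC descent}
J\times^{J_t^+}t\exp(\Omega)\longrightarrow J
\end{equation}
with constant Jacobian $D^H(t)$. To pass from $H_0$ to $H$, one uses that $1-\Ad(te^X)$ is invertible on $\Fn/\Fn_t$. The image of \eqref{HC descent} is $\mathrm{cl}^{-1}(U(t,\Omega))$ for a subset $U(t,\Omega)$ of $\CC$. These subsets form a basis of compact open sets for a Hausdorff topology on $\CC$. The classes of compact elements form a compact open subset $\CC^c$.

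Let $\CC_i$ be the set of classes with $\dim G_t=i$. Near $t\in\CC_i$ it is the quotient of $t\exp(\bar\Fz_t)$ by the finite group $J_t^+/J_t$.

\begin{defn}
$\CS(G,H)$ is the set of $t\in\CC$ such that $G_t$ is quasi-split, $(G_t,H_t)$ is minimal, and $Z_t/A$ is anisotropic. Near such a $t\in\CC_i$, we give $\CC_i$ the image of the measure $[J_t^+:J_t]^{-1}dX$ on $\bar\Fz_t$, where $dX$ gives volume $1$ to $Z_t(F)/A(F)$. The measure $dt$ is the sum of these measures over $i$.
\end{defn}

This is the support of \cite[Remark 3.4]{Wan}. The measure is that of \cite[Definition 6.1]{Wan}, including the factor $|W(H_0,T)|^{-1}|Z_{H_0}(T)(F):H_{0,T}(F)|^{-1}$. The support meets each $\CC_i$ in an open and closed subset. It lies in $\CC^c$, because a power of $t$ lies in $Z_t$.

Let $U_i(k)\subset\CC$ be the open and closed set on which at least $i$ eigenvalues $x$ of $\Ad\,t$ on $\Fg$ satisfy $|x-1|\le q^{-2k}$. For $\mathbf k=(k_1,\dots,k_{\dim G})$ put
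$$V_i(\mathbf k)=\CC^c\setminus\bigcup_{j>i}U_j(k_j),\qquad\CS(\mathbf k)=\bigcup_i\ \CS(G,H)\cap\CC_i\cap V_i(\mathbf k).$$
Each term of the last union is compact. For a function $f$ that is locally constant on each stratum, we define
$$\pv\int f\,dt=\lim_{k_{\dim G}\to\infty}\cdots\lim_{k_1\to\infty}\int_{\CS(\mathbf k)}f\,dt.$$
The sets $\CS(\mathbf k)$ increase to $\CS(G,H)$. So this is the usual integral if $f$ is integrable or nonnegative.

The same definitions apply to semisimple classes in $\Fh_0/\Fz$, with $Z$ in place of $A$ and with the eigenvalues of $\ad\,X$ in place of the $x-1$. They give a measured set $\CS(\Fg,\Fh)$, and a principal value on its intersection with each $\Omega_k$.

\section{The Euler class}
\subsection{Models}
In this subsection $J$ is any unimodular locally profinite group, acting on a locally compact totally disconnected space $\CX$.

\begin{defn}
A \emph{model} for $(\CX,J)$ is a semi-simplicial $J$-set $\Delta$ with compact open stabilizers $J_\sigma$, together with compact open subsets $\CX_\sigma\subset\CX$, such that:
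\begin{itemize}
\item $\CX_{g\sigma}=g\CX_\sigma$, and $\CX_\sigma\subset\CX_\tau$ when $\tau$ is a face of $\sigma$;
\item $\CX_\sigma$ is empty outside finitely many orbits of simplices;
\item for each $x\in\CX$, the subcomplex $\Delta_x=\{\sigma\mid x\in\CX_\sigma\}$ is contractible.
\end{itemize}
The \emph{Euler class} $\eu(\CX,J)$ is the image, in the coinvariants $C_c^\infty(\CX)_J$, of
\begin{equation}\label{euler}
\sum_{\sigma\in\Delta/J}(-1)^{\dim\sigma}\vol(J_\sigma)^{-1}1_{\CX_\sigma}.
\end{equation}
\end{defn}

Let $\CA=C_c^\infty(\CX\times J)$ be the crossed product algebra, with
$$(ab)(x,g)=\int_J a(x,h)\,b(h^{-1}x,h^{-1}g)\,dh.$$
Put $e_\sigma=1_{\CX_\sigma}e_{J_\sigma}\in\CA$, which is an idempotent. The modules
$$P_i=\bigoplus_{\dim\sigma=i}C^\infty(\CX_\sigma)\simeq\bigoplus_{\sigma\in\Delta/J,\ \dim\sigma=i}\CA e_\sigma$$
form a complex. Its stalk at $x$ is the chain complex of $\Delta_x$. Hence $P_\bullet$ is a finite resolution of $C_c^\infty(\CX)$ by finitely generated projective $\CA$-modules.

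\begin{prop}\label{euler prop}
Suppose that $(\CX,J)$ has a model.
\begin{enumerate}
\item $\eu(\CX,J)$ does not depend on the model. In particular, it is preserved by equivariant homeomorphisms.
\item If a noncompact central element of $J$ acts trivially on $\CX$, then $\eu(\CX,J)=0$.
\item $\eu(\CX,J)$ restricts to $\eu(\CX',J)$ on any closed invariant subset $\CX'$. If $J'\subset J$ is open of finite index, then $\eu(\CX,J')$ maps to $[J:J']\,\eu(\CX,J)$.
\item Let $\CX=J\times^{J'}\CX'$ with $J'$ closed and unimodular. Let $\beta$ be a locally constant function on $J$, with support proper over $J/J'$, such that $\int_{J'}\beta(gh)dh=1$ for all $g$. If $\Psi$ is the function \eqref{euler}, then $x\mapsto\int_J\beta(g)\Psi(gx)dg$ represents $\eu(\CX',J')$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $J$ is unimodular, $a\mapsto a(\cdot,1)$ is a trace $\CA\to C_c^\infty(\CX)_J$. It assigns a Lefschetz number to each endomorphism of $P_\bullet$. Projective resolutions are unique up to homotopy, so this number depends only on the induced endomorphism of $C_c^\infty(\CX)$. For the identity it is \eqref{euler}, which proves (1). A central element $z$ as in (2) induces the identity of $C_c^\infty(\CX)$. Its Lefschetz number is $0$, since $1\notin zJ_\sigma$ for every $\sigma$. This proves (2). For (3), use the same $\Delta$.

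For (4), use the same $\Delta$ with $\CX'_\sigma=\CX_\sigma\cap\CX'$. Each $\CX_\sigma$ has compact image in $J/J'$, so only finitely many $J'$-orbits of simplices occur, and we get a model. The function in question is $\sum_{\sigma\in\Delta}(-1)^{\dim\sigma}\beta_\sigma1_{\CX'_\sigma}$. Here $\beta_\sigma$ is the mean of $\beta$ over $\{g\mid g\sigma=\sigma_0\}$, and $\sigma_0$ is the chosen representative of $J\sigma$. The sum of the $\beta_\sigma$ over a $J'$-orbit is $\vol(J'_\sigma)^{-1}$.
\end{proof}

\subsection{The building}\label{sec building}
Let $C$ be a subtorus of $Z$; we will only need $C=A$ and $C=Z$. Put $J=H(F)/C(F)$ and $J_0=H_0(F)/C(F)$. The group $J_0$ acts properly and cocompactly on the extended Bruhat--Tits building $\Delta_0$ of $H_0/C$.

Choose a faithful representation $V$ of $H_0/C$ that contains $\Fg$. By Landvogt \cite{La}, there is an equivariant map $x\mapsto\|\cdot\|_x$ from $\Delta_0$ to the space of norms on $V$ with the following property. On each apartment, in a suitable basis of $V$, one has $\|v\|_x=\max_i|v_i|\,q^{l_i(x)}$ with affine functions $l_i$. Cut the apartments along their walls and along the hyperplanes $l_i\in\mathbb Z$, and take the barycentric subdivision. Then $\Delta_0$ becomes a locally finite semi-simplicial $J_0$-set with finitely many orbits. For every $v\in V$, the set $\{x\mid\|v\|_x\le1\}$ is a convex subcomplex.

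Let $V_\sigma$ be the lattice of all $v$ with $\|v\|_x\le1$ on $\sigma$. Put $\Fs_\sigma=\bigoplus_i(\Fs\cap\Fg(i)\cap V_\sigma)$. Let $N_\sigma$ be the compact open subgroup of $N(F)$ generated by $\exp\bigoplus_{i>0}(\Fg(i)\cap V_\sigma)$. These objects are equivariant, they increase on passing to a face, and
\begin{equation}\label{contract}
\kappa\Fs_\sigma\subset\Fs_\sigma,\qquad\gamma N_\sigma\gamma^{-1}\subset N_\sigma.
\end{equation}
Let $\Delta$ be the semi-simplicial $J$-set of pairs $(nN_\sigma,\sigma)$ with $n\in N(F)$. We identify $\sigma$ with $(N_\sigma,\sigma)$. Then $\Delta/J=\Delta_0/J_0$ and $J_\sigma=J_{0,\sigma}N_\sigma$. Put $\Sigma_\sigma=N_\sigma(\Xi+\Fs_\sigma)$ and $\CZ_\sigma=\CZ\cap\Sigma_\sigma$, and extend these to $\Delta$ by equivariance.

\begin{lem}\label{model}
The sets $\CZ_\sigma$ make $\Delta$ a model for $\CZ$. The sets $\CI\cap(\CZ_\sigma\times J_\sigma)$ make it a model for $\CI^c$, where
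$$\CI=\{(Y,h)\in\CZ\times J\mid hY=Y\},\qquad\CI^c=\{(Y,h)\in\CI\mid h\text{ is compact}\}.$$
\end{lem}
\begin{proof}
Let $Y=n(\Xi+s)\in\Sigma$. By \eqref{slice}, the simplices of $\Delta$ whose subset of $\Sigma$ contains $Y$ form a complex $\Delta_Y$ isomorphic to $\{\sigma\in\Delta_0\mid s\in\Fs_\sigma\}$. This complex is convex. If $Y\in\CZ$, it is nonempty by Lemma \ref{unstable}. If moreover a compact element $h$ fixes $Y$, then $h=nh_0n^{-1}$ with $h_0\in J_0$ compact and $h_0s=s$. The fixed set of $h_0$ in $\Delta_Y$ is convex, and it is nonempty by the Bruhat--Tits fixed point theorem.
\end{proof}

\section{The constants $a_\CO(G,H)$}\label{sec const}
Keep $C$ and $J$ as above, and put $\Fj=\Fh/\Fc$. For an invariant subset $\Omega\subset\Fj$, let
$$\CY(\Omega)=\{(Y,X)\in\CZ\times\Omega\mid[X,Y]=0\}.$$
Let $\mu$ be a finite combination of orbital measures supported in $\Fc^\perp$. For $\Psi\in C_c^\infty(\Fg\times\Fj)$ define
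\begin{equation}\label{Theta Lie}
\Theta^\mu_r(\Psi)=\int_\Fj\int_\Fg\Psi(\hbar Y,X)\,\psi(\la Y-\hbar^{-1}\Xi,X\ra)\,d\mu(Y)\,dX.
\end{equation}
This distribution is $J$-invariant.

\begin{lem}\label{support Lie}
Suppose that $\Psi$ vanishes on $\CY(\Fj)$. There are an integer $r_0$ and a compact set $E\subset\Fg$ without nilpotent elements, both independent of $\mu$, such that $\Theta_r^\mu(\Psi)=0$ whenever $r\ge r_0$ and $\hbar\,\mathrm{supp}\,\mu$ does not meet $E$.
\end{lem}
\begin{proof}
We may assume that $\Psi$ is supported in a small neighborhood of a point $(Y_1,X_1)\notin\CY(\Fj)$. If $Y_1$ is not nilpotent, take for $E$ the projection of the support. If $Y_1\notin\Sigma$, the integral over $X$ vanishes for large $r$, since it forces $\hbar Y$ to be within $O(|\hbar|)$ of $\Sigma$.

If $[X_1,Y_1]\ne0$, choose $W\in\Fg$ with $\zeta=\psi(\la[W,Y_1],X_1\ra)\ne1$. Substitute $e^{\hbar W}Y$ for $Y$ in \eqref{Theta Lie}. When $\hbar Y$ is bounded, we have $e^{\hbar W}Y=Y+[W,\hbar Y]+O(|\hbar|)$. So for large $r$ the substitution multiplies the integrand by $\zeta$, and the integral vanishes.
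\end{proof}

For fixed $\mu$, the condition involving $E$ holds for all large $r$. Hence the sequence $\Theta_r^\mu$ defines a linear map on $C_c^\infty(\CY(\Fj))_J$.

For the rest of this section let $C=Z$, so that $\Fj=\Fh^\flat$. Fix $c$ so large that $\exp$ identifies $\Omega_c$ with an open and closed set of compact elements of $J$. Then $(Y,X)\mapsto(Y,\exp(\varpi^{2(c-k)}X))$ identifies $\CY(\Omega_k)$ with an open and closed subset of $\CI^c$. In particular $\CY(\Omega_k)$ has a model. Its Euler class is represented by
$$\Psi_k(Y,X)=\Psi_0(Y,\varpi^{-2k}X),\qquad\Psi_0=\sum_{\sigma\in\Delta/J}(-1)^{\dim\sigma}\vol(J_\sigma)^{-1}\phi_\sigma\otimes f_\sigma.$$
Here $\phi_\sigma\in C_c^\infty(\Fg)$ is any extension of $1_{\Sigma_\sigma}$, and $f_\sigma$ is the characteristic function of $\{X\in\Omega_0\mid\exp(\varpi^{2c}X)\in J_\sigma\}$.

\begin{prop}\label{homogeneity}
\begin{enumerate}
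\item $\Theta_r^\mu(\Psi_k)$ has a constant value $\ell_k(\mu)$ for $r\gg0$. For fixed $\mu$, the bound on $r$ is uniform in $k\le0$.
\item For a nilpotent orbit $\CO$, we have $\ell_k(\mu_\CO)=q^{-k(2\dim\Fh^\flat-\dim\CO)}\ell_0(\mu_\CO)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\Psi^\sharp(Y,X)=\delta^{-1}\Psi(\kappa^{-1}Y,\gamma^{-1}X)$, and let $\mu^{(k)}$ be the image of $\mu$ under multiplication by $\varpi^{2k}$. Changes of variables give
\begin{equation}\label{scaling}
\Theta^\mu_{r+1}(\Psi^\sharp)=\Theta_r^\mu(\Psi),\qquad\Theta_r^\mu(\Psi_k)=q^{-2k\dim\Fh^\flat}\,\Theta_{r-k}^{\mu^{(k)}}(\Psi_0).
\end{equation}
The map $(Y,X)\mapsto(\kappa Y,\gamma X)$ carries our model for $\CY(\Omega_0)$ to another model, whose stabilizers $\gamma J_\sigma\gamma^{-1}$ have volume $\delta\,\vol(J_\sigma)$. So $\Psi_0^\sharp$ also represents the Euler class. Therefore $\Psi_0-\Psi_0^\sharp$ is the sum of a function that is zero in the $J$-coinvariants and a function that vanishes on $\CY(\Fj)$.

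By Lemma \ref{support Lie}, there are $r_0$ and $E$ with the following property: for every $\mu$, we have $\Theta^\mu_{r+1}(\Psi_0)=\Theta_r^\mu(\Psi_0)$ if $r\ge r_0$ and $\varpi^{2r+2}\mathrm{supp}\,\mu$ misses $E$. Apply this to $\mu^{(k)}$ and $r-k$. The condition involving $E$ is then independent of $k$, and (1) follows. Part (2) follows from \eqref{scaling}, since $\mu_\CO^{(k)}=q^{k\dim\CO}\mu_\CO$.
\end{proof}

\begin{defn}
If $G$ is quasi-split, $(G,H)$ is minimal and $\CO$ is regular, we put
$$a_\CO(G,H)=\ell_0(\mu_\CO)=\sum_{\sigma\in\Delta/J}(-1)^{\dim\sigma}\vol(J_\sigma)^{-1}\,\Theta_r^{\mu_\CO}(\phi_\sigma\otimes f_\sigma),\qquad r\gg0.$$
\end{defn}

This number does not depend on the model or on the Haar measure. We always have $\dim\CO\le2\dim\CB\le2\dim\Fh^\flat$. So Proposition \ref{homogeneity} gives
\begin{equation}\label{limit}
\lim_{k\to\infty}\ell_k(\mu_\CO)=\begin{cases}a_\CO(G,H)&\text{if $\CO$ is regular and $(G,H)$ is minimal,}\\0&\text{otherwise.}\end{cases}
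\end{equation}

\section{The proof of Theorem \ref{main}}
In this section $C=A$, and $\CA=C_c^\infty(\CZ\times J)$.

\subsection{Quantization}
Put $\chi_r(h)=\chi(\gamma^{-r}h\gamma^r)$. This character agrees with $\chi$ on $H_0(F)$, and it is given by $\psi(\la\hbar^{-1}\Xi,\cdot\ra)$ on $N(F)$. Let $\pi_r=\pi\otimes\chi_r^{-1}$, a representation of $J$. For $\phi\in C_c^\infty(\Fg)$ and $\Psi\in C_c^\infty(\Fg\times J)$ define operators of finite rank
$$\Op_r(\phi)=\int_\Fg\check\phi_r(W)\pi(e^W)\,dW,\qquad\Op_r(\Psi)=\int_J\Op_r(\Psi(\cdot,h))\,\pi_r(h)\,dh.$$

\begin{lem}\label{quant}
The sequence $\Op_r$ defines an algebra homomorphism on $\CA$. That is, for $r\gg0$ we have $\Op_r(\Psi\Psi')=\Op_r(\Psi)\Op_r(\Psi')$, and $\Op_r(\Psi)=0$ if $\Psi$ vanishes on $\CZ\times J$.
\end{lem}
\begin{proof}
Let $\Lambda\subset\Fg$ be a lattice, and $L$ its dual lattice with respect to $\psi(\la\,,\ra)$. The higher terms in the Campbell--Hausdorff formula are $O(|\hbar|^2)$ on $\hbar L$. Hence, for $r\gg0$, the set $\exp(\hbar L)$ is a group, and $e^W\mapsto\psi(\la\hbar^{-1}Y_1,W\ra)$ is a character of it for any given $Y_1$. The operator $\Op_r(1_{Y_1+\Lambda})$ is the projector onto the corresponding eigenspace. Any finite set of functions $\phi$ lies in the span of the characteristic functions of cosets of a single $\Lambda$. So $\Op_r(\phi\phi')=\Op_r(\phi)\Op_r(\phi')$ for $r\gg0$. Since also $\pi(h)\Op_r(\phi)\pi(h)^{-1}=\Op_r(\phi\circ\Ad\,h^{-1})$, the first assertion follows.

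For the second, we may take $\Psi=1_{Y_1+\Lambda}\otimes f$, where $Y_1+\Lambda$ is disjoint from the nilpotent cone or from $\Sigma$. In the first case, (G1) shows that the projector $\Op_r(1_{Y_1+\Lambda})$ has trace
$$\sum_\CO c_{\pi,\CO}(1)\,\mu_\CO(\hbar^{-1}(Y_1+\Lambda))=0,$$
so it vanishes. In the second case, $\exp(\hbar(L\cap\Fh))$ acts on the image of $\pi_r(f)$ by the character attached to $\hbar^{-1}\Xi$, for $r\gg0$. This differs from the character attached to $\hbar^{-1}Y_1$, because $Y_1-\Xi\notin\Lambda+\Fh^\perp$. So the projector kills that image.
\end{proof}

The formula $\Psi^\sharp(Y,h)=\delta^{-1}\Psi(\kappa^{-1}Y,\gamma^{-1}h\gamma)$ defines an automorphism of $\CA$, and
\begin{equation}\label{shift}
\pi(\gamma)\Op_r(\Psi)\pi(\gamma)^{-1}=\Op_{r+1}(\Psi^\sharp).
\end{equation}

\subsection{A finite complex}
Let $P_\bullet$ be the resolution attached to the model for $\CZ$ in Lemma \ref{model}, with idempotents $e_\sigma=1_{\CZ_\sigma}e_{J_\sigma}$.

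\begin{prop}\label{index}
The homology $H_\bullet(J,\pi_0)$ is finite dimensional, and for $r\gg0$
$$\EP(\pi,\chi)=\sum_{\sigma\in\Delta/J}(-1)^{\dim\sigma}\,\tr\,\Op_r(e_\sigma).$$
\end{prop}
\begin{proof}
Let $j:\pi_0\to\bar\pi$ be the projection onto the $N(F)$-coinvariants. Taking these coinvariants is exact, so $H_\bullet(J,\pi_0)=H_\bullet(J_0,\bar\pi)$. The building is contractible, so this is the homology of the complex
$$D_\bullet=\bigoplus_{\sigma\in\Delta_0/J_0}\bar\pi^{J_{0,\sigma}}.$$
If a face of a representative $\sigma$ is $g\tau$, with $g\in J_0$ and $\tau$ a representative, the corresponding face map is $e_{J_{0,\tau}}g^{-1}$.

For idempotents $e,e'$, a map $\CA e\to\CA e'$ is right multiplication by some $x\in e\CA e'$. The anti-involution $x^\vee(Y,h)=x(h^{-1}Y,h^{-1})$ fixes the idempotents of any model. For such idempotents we therefore get a map $\Op_r(x^\vee):\Op_r(e)\pi\to\Op_r(e')\pi$. By Lemma \ref{quant}, this construction respects any given finite set of relations when $r\gg0$. So it takes finite complexes to complexes, and homotopy equivalences to homotopy equivalences. From $P_\bullet$ we obtain a finite dimensional complex
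$$C^r_\bullet=\bigoplus_{\sigma\in\Delta/J}C^r_\sigma,\qquad C^r_\sigma=\Op_r(e_\sigma)\pi,$$
with face maps $\pi_r(e_{J_\tau}g^{-1})$. The map $j_r=j\circ\pi(\gamma)^{-r}$ is a chain map $C_\bullet^r\to D_\bullet$.

Transport the model by $(\kappa,\Ad\,\gamma)$. The new model is built from $\kappa\Fs_\sigma$ and $\gamma N_\sigma\gamma^{-1}$, and its idempotents are the $e_\sigma^\sharp$. By \eqref{contract} it maps to the old model. This gives a map between two projective resolutions of $C_c^\infty(\CZ)$ that lifts the identity, hence a homotopy equivalence. On the $\sigma$-term it corresponds to the element $x^\vee=e_\sigma e_\sigma^\sharp=e_{J_\sigma}e_\sigma^\sharp$. Using \eqref{shift}, we conclude that for $r\gg0$ the maps
$$t_r=\pi_{r+1}(e_{J_\sigma})\pi(\gamma):C_\sigma^r\to C_\sigma^{r+1}$$
form a quasi-isomorphism $C^r_\bullet\to C^{r+1}_\bullet$. Clearly $j_{r+1}t_r=j_r$. It remains to show that $\varinjlim C_\sigma^r\to\bar\pi^{J_{0,\sigma}}$ is bijective.

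\emph{Injectivity.} By \eqref{contract}, the composite of $k$ transition maps is
$$\pi_{r+k}(e_{J_\sigma})\pi(\gamma)^k=\pi(\gamma)^k\,\pi_r(e_{\gamma^{-k}J_\sigma\gamma^k}).$$
The groups $\gamma^{-k}N_\sigma\gamma^k$ exhaust $N(F)$. So any vector killed by $j_r$ is killed by this composite for large $k$.

\emph{Surjectivity.} Let $j(v)\in\bar\pi^{J_{0,\sigma}}$, and put $v_r=\pi_r(e_{J_\sigma})\pi(\gamma)^rv$. Then $j_r(v_r)=j(v)$. We show that $v_r\in C^r_\sigma$ for $r\gg0$. Choose a graded lattice $\Lambda$ with $(\Xi+\Lambda)\cap\Sigma\subset\Sigma_\sigma$. Let $L$ be its dual, and put $\phi=1_{\Xi+\Lambda}$. For $r\gg0$ we have
$$\exp(\hbar L)=\exp(\hbar L\cap\Fn)\exp(\hbar L\cap\bar\Fp),\qquad\bar\Fp=\bigoplus_{i\le0}\Fg(i).$$
The character attached to $\hbar^{-1}\Xi$ is trivial on the second factor, and that factor fixes $\pi(\gamma)^rv$. The first factor lies in $N_\sigma$, and there the character is $\chi_r$. Hence $v_r=\Op_r(e_{J_\sigma}\phi)\pi(\gamma)^rv$. In $\CA$ we have $e_\sigma\cdot e_{J_\sigma}\phi=e_{J_\sigma}\phi$, so $v_r\in C^r_\sigma$.

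Homology commutes with direct limits. Thus $H_\bullet(D_\bullet)=H_\bullet(C^r_\bullet)$ for $r\gg0$, and the proposition follows.
\end{proof}

\subsection{Descent}
For $\Psi\in C_c^\infty(\Fg\times J)$ put
\begin{equation}\label{Theta}
\Theta_r(\Psi)=\tr\,\Op_r(\Psi)=\int_J\chi_r(h)^{-1}\int_\Fg\check\Psi_r(W,h)\,\theta_\pi(e^Wh)\,dW\,dh.
\end{equation}
This is $J$-invariant, and by Lemma \ref{quant} it is a trace on $\CA$. If $\Psi\in\CA$ is supported near a point $(Y,h)$ with $hY\neq Y$, there is a function $\phi$ with $\phi\Psi=\Psi$ and $\Psi\phi=0$. Then $\Theta_r(\Psi)=0$. So the sequence $\Theta_r$ factors through $C_c^\infty(\CI)_J$.

For a compact open set $U\subset\CC^c$, let $\CI_U=\{(Y,h)\in\CI\mid\mathrm{cl}(h)\in U\}$, and put $I(U)=\Theta_r(\eu(\CI_U,J))$. This is a finitely additive function of $U$. Since $e_\sigma$ restricts to $\vol(J_\sigma)^{-1}1_{\CI\cap(\CZ_\sigma\times J_\sigma)}$ on $\CI$, Proposition \ref{index} says that
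$$\EP(\pi,\chi)=I(\CC^c).$$

\begin{prop}\label{descent}
Let $t\in\CC^c$, and let $\Omega=\Omega'\times\Omega_k$ be a sufficiently small chart at $t$. If $Z_t/A$ is isotropic, then $I(U(t,\Omega))=0$. Otherwise
$$I(U(t,\Omega))=\frac{D^H(t)\chi(t)^{-1}\vol(\Omega')}{[J_t^+:J_t]}\sum_\CO c_{\pi,\CO}(t)\,\ell_k(\mu_\CO).$$
Here $\CO$ runs over all nilpotent orbits of $\Fg_t$, and $\ell_k$ refers to the pair $(G_t,H_t)$.
\end{prop}
\begin{proof}
Put $U=U(t,\Omega)$, $\mu=\sum c_{\pi,\CO}(t)\mu_\CO$ and $\Fq=(1-\Ad\,t)\Fg$. For $X\in\Omega$, the map $1-\Ad(te^X)$ is invertible on $\Fq$. So $te^X$ fixes $Y$ if and only if $Y\in\Fg_t$ and $[X,Y]=0$. Also $\CZ\cap\Fg_t$ is the set $\CZ$ of the pair $(G_t,H_t)$. Hence \eqref{HC descent} gives
$$\CI_U\simeq J\times^{J_t^+}\CY(\Omega),$$
where $\CY(\Omega)$ is formed for $(G_t,H_t)$.

Let $\Psi\in C_c^\infty(\Fg\times\mathrm{cl}^{-1}(U))$ extend the function \eqref{euler} for $\CI_U$. Choose $\beta$ as in Proposition \ref{euler prop}(4), and put
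$$\Psi'(Y,X)=\int_J\beta(g)\,\Psi(gY,gte^Xg^{-1})\,dg,\qquad X\in\Omega.$$
This function has compact support, and its restriction to $\CY(\Omega)$ represents $\eu(\CY(\Omega),J_t^+)$. By \eqref{HC descent} and \eqref{Theta},
\begin{equation}\label{step}
\Theta_r(\Psi)=\frac{D^H(t)}{\chi(t)}\int_\Omega\psi(-\la\hbar^{-1}\Xi,X\ra)\int_\Fg\check\Psi'_r(W,X)\,\theta_\pi(e^Wte^X)\,dW\,dX.
\end{equation}

In the inner integral, write $e^Wte^X=e^{W_1}te^{X+W_2}e^{-W_1}$ with $W_1\in\Fq$ and $W_2\in\Fg_t$ small. This is an analytic change of variables. Its linear part is
$$W=(1-\Ad(te^X))W_1+T_XW_2,\qquad T_X=\frac{e^{\ad X}-1}{\ad\,X}.$$
On the support of $\check\Psi'_r$ the remainder is $O(|\hbar|^2)$, uniformly for $X$ in a compact set. So for $r\gg0$ the remainder changes neither $\check\Psi'_r$ nor the absolute value of the Jacobian. By (G1) we have $\theta_\pi(te^{X+W_2})=\hat\mu(X+W_2)$. Fourier inversion then shows that the inner integral is
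$$\int_{\Fg_t}\Psi'\big(\hbar\,(T_X^*)^{-1}Y,X\big)\,\psi(\la Y,X\ra)\,d\mu(Y),$$
where $T_X^*$ is the adjoint of $T_X$ on $\Fg_t$. When $[X,Y]=0$ we have $T_X^*Y=Y$. By Lemma \ref{support Lie} we may therefore drop $T_X^*$.

The distribution $\Theta_r^\mu$ is $J_t^+$-invariant. So \eqref{step} and Proposition \ref{euler prop}(3) give
$$I(U)=\frac{D^H(t)\chi(t)^{-1}}{[J_t^+:J_t]}\,\Theta_r^\mu\big(\eu(\CY(\Omega),J_t)\big).$$
The central subgroup $Z_t(F)/A(F)$ of $J_t$ acts trivially on $\CY(\Omega)$. If it is noncompact, the Euler class vanishes by Proposition \ref{euler prop}(2). If it is compact, give it volume $1$. Then a model for $\CY(\Omega_k)$ under $H_t(F)/Z_t(F)$ is also a model for $\CY(\Omega)=\Omega'\times\CY(\Omega_k)$ under $J_t$, with the same volumes. The integrand of \eqref{Theta Lie} is constant along $\Omega'$, so we get $\vol(\Omega')\ell_k(\mu)$.
\end{proof}

\subsection{End of the proof}
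Let $f$ be the integrand of \eqref{formula}. It is locally constant on each stratum. Fix $i$ and the $k_j$ with $j>i$. The set $V=V_i(\mathbf k)$ is compact and open, and it does not meet $\CC_j$ for $j>i$. As $k\to\infty$, the compact sets $V\cap U_i(k)$ decrease to $V\cap\CC_i$.

Partition $V\cap\CC_i$ into finitely many pieces of the form $t\exp(\Omega')$, small enough for Proposition \ref{descent} and for $f$ to be constant on each. For large $k$, the set $V\cap U_i(k)$ is the disjoint union of the corresponding sets $U(t,\Omega'\times\Omega_k)$. Proposition \ref{descent} and \eqref{limit} give
\begin{equation}\label{stratum}
\lim_{k_i\to\infty}I\big(V_i(\mathbf k)\cap U_i(k_i)\big)=\int_{\CS(G,H)\cap\CC_i\cap V_i(\mathbf k)}f\,dt.
\end{equation}
For every $\mathbf k$, the sets $V_i(\mathbf k)\cap U_i(k_i)$ partition $\CC^c$. Hence
$$\EP(\pi,\chi)-\int_{\CS(\mathbf k)}f\,dt=\sum_i\varepsilon_i(k_i,k_{i+1},\dots),$$
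where $\varepsilon_i\to0$ as $k_i\to\infty$, by \eqref{stratum}. Letting $k_1,k_2,\dots$ tend to infinity in turn proves that the principal value exists and that \eqref{formula} holds.

Finally, let $\pi$ be irreducible and supercuspidal, with central character $\eta$. It is a direct summand of the space $C_c^\infty(G(F),\eta)$ of $\eta$-equivariant functions with compact support modulo the center. The group $J$ acts properly on $G(F)/Z_G(F)$. So $C_c^\infty(G(F),\eta)\otimes\chi^{-1}$ is a projective $J$-module, and the higher homology of $\pi_0$ vanishes. This proves Theorem \ref{main}.\qed

\medskip
The arguments of the last two subsections apply also to $\Theta_r^\mu$, with $C=Z$. Indeed, $\Theta_r^\mu$ is given by \eqref{Theta} with $\hat\mu(X+W)$ in place of $\theta_\pi(e^Wh)$, and Lemma \ref{support Lie} shows that it factors through $\CY(\Fh^\flat)$. Near a semisimple $X_0$, one uses the change of variables $X_0+X+W=e^{W_1}(X_0+X+W_2)$, for which $T_X=1$. The result is
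\begin{equation}\label{Lie formula}
\ell_k(\mu)=\pv\int_{\CS(\Fg,\Fh)\cap\Omega_k}D^H(X)\sum_{\CO\in Nil_{reg}(\Fg_X)}a_\CO(G_X,H_X)\,c_{\mu,\CO}(X)\,dX.
\end{equation}

\section{The proof of Theorem \ref{main coeff}}\label{sec coeff}
In the first two subsections, $G$ is quasi-split, $(G,H)$ is minimal, and $J=H(F)/Z(F)$.

\subsection{Counting orbits}
Call a regular semisimple $Y\in\Fz^\perp$ \emph{generic} if the following holds over $\bar F$: whenever $B'$ is a Borel subgroup and a conjugate of $Y$ lies in $\Sigma\cap\Fb'$, the group $H\cap B'$ contains no torus larger than $Z$.

The generic elements contain a nonempty Zariski open subset of $\Fz^\perp$. To see this, let $X$ be tangent to a torus of $H\cap B'$, and let $Y'\in\Sigma\cap\Fb'$. Then $\la Y',X\ra=\la\Xi,X\ra=0$. If $X\notin\Fz$, this is a proper linear condition on the image of $Y'$ in the abstract Cartan algebra. Finitely many such conditions suffice, one for each $H$-orbit on $\CB$.

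Let $Y$ be generic, and let $\CO_Y$ be its $G(F)$-orbit. The points of $\CO_Y\cap\Sigma$ have finite stabilizers in $J$. So the moment map $\CO_Y\to(\Fh^\flat)^*$ is a submersion along this fiber. By minimality, the fiber has dimension $2\dim\CB-\dim\Fh^\flat=\dim J$. It is therefore a finite union of open and closed orbits $JY_i$. We put
$$n(Y)=\sum_i|J_{Y_i}|^{-1}.$$

\begin{prop}\label{prop count}
For generic $Y$ and $k\ll0$,
\begin{equation}\label{count}
n(Y)=\pv\int_{\CS(\Fg,\Fh)\cap\Omega_k}D^H(X)\sum_{\CO\in Nil_{reg}(\Fg_X)}a_\CO(G_X,H_X)\,c_{\mu_Y,\CO}(X)\,dX.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{Lie formula} we must show that $\ell_k(\mu_Y)=n(Y)$ for $k\ll0$. By Proposition \ref{homogeneity}(1) we can fix one large $r$ such that $\ell_k(\mu_Y)=\Theta_r^{\mu_Y}(\Psi_k)$ for all $k\le0$.

As $k\to-\infty$, the integral over $X$ in \eqref{Theta Lie} produces an approximate delta function, with shrinking support, at the point $\hbar^{-1}\Xi$ of $(\Fh^\flat)^*$. The fiber of the moment map over this point is $\bigcup_iJ\gamma^rY_i$, and the map is a submersion along it. Each of these orbits is Lagrangian in $\CO_Y$. So the Liouville measure induces on it the quotient of the Haar measure of $J$ by the counting measure of the stabilizer. Since $\hbar\gamma^rY_i=\kappa^rY_i$, we obtain for $k\ll0$
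$$\ell_k(\mu_Y)=\sum_i|J_{Y_i}|^{-1}\int_J\Psi_0(h\kappa^rY_i,0)\,dh.$$
By the definition of $\Psi_0$, the last integral is the Euler characteristic of the complex $\Delta_{\kappa^rY_i}$ from the proof of Lemma \ref{model}. This complex is convex. It is finite, because the orbit map is proper. It is nonempty if $r$ is large, because $\kappa^rY_i\to\Xi$. So the integral equals $1$.
\end{proof}

The point $X=0$ contributes $\sum_\CO a_\CO(G,H)\Gamma_\CO(Y)$ to \eqref{count}. All other points have $\dim G_X<\dim G$. With (G2), this proves Theorem \ref{main coeff}(1).

\subsection{The sum of the coefficients}
Use the notation of (G3), and let $Y\in\Ft_0$ be generic. There is an $H(F)$-equivariant map
$$\CO_Y\cap\Sigma\to\CB(F),\qquad gY\mapsto gB_0g^{-1}.$$
Let $B'\in\CB(F)$ lie in the open $H$-orbit, so that $\Fg=\Fh+\Fb'$ and $\Fh\cap\Fb'=\Fz$. A preimage of $B'$ is the same as a linear form on $\Fg$ with prescribed restrictions to $\Fh$ and to $\Fb'$, and these restrictions both vanish on $\Fz$. So $B'$ has exactly one preimage. It follows that the open orbit contributes
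\begin{equation}\label{open}
\sum_{B'}\,[H(F)\cap B'(F):Z(F)]^{-1}>0
\end{equation}
to $n(Y)$, where $B'$ runs over the open $H(F)$-orbits in $\CB(F)$.

We now prove $\nu(G,H)=n(Y)>0$ by induction on $\dim G$. By Proposition \ref{homogeneity}(2), $\ell_0(\mu_0)=\ell_1(\mu_0)$. So \eqref{Lie formula} gives
$$\pv\int_{\CS(\Fg,\Fh)\cap(\Omega_0\setminus\Omega_1)}D^H(X)\,\nu(G_X,H_X)\,c_{\mu_0}(X)\,dX=0.$$
By induction $\nu(G_X,H_X)>0$, and by (G3) $c_{\mu_0}\ge0$. The integrand is locally constant on each stratum, so it vanishes identically. By (G3) and scaling, we conclude:
\begin{equation}\label{no torus}
\text{no nonzero element of $\CS(\Fg,\Fh)$ is conjugate into $\Ft_0/\Fz$.}
\end{equation}
Thus only $X=0$ contributes to \eqref{count}. As $\Gamma_\CO(Y)=1$ for regular $\CO$, we get $n(Y)=\nu(G,H)$. This is positive by \eqref{open}.

Assume now that the little Weyl group of $M/H_0$ is $W_M$. We claim that every $B'$ in the image of our map lies in the open orbit. Let $Y'$ be a preimage of $B'$, and let $B'_M$ be the image of $B'\cap P$ in $M$. The group $H\cap B'$ surjects onto $H_0\cap B'_M$. By genericity, the latter contains no torus larger than $Z$, so the orbit of $B'_M$ has maximal rank. By Knop \cite[Theorem 6.2]{Kn95}, $W_M$ acts transitively on the orbits of maximal rank, and the little Weyl group fixes the open orbit. Hence $B'_MH_0$ is open in $M$, and $B'_M\Xi$ is open in $\Fg(-2)$.

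The image of $\Fn\cap\Fb'$ in $\Fn/[\Fn,\Fn]=\Fg(2)$ is $B'_M$-stable. It is orthogonal to $\Xi$, because $\la\Xi,X\ra=\la Y',X\ra=0$ for $X\in\Fn\cap\Fb'$. So this image is zero. For a maximal torus of $B'\cap P$, all roots in $\Fn/[\Fn,\Fn]$ are then negative for $B'$, and so are all roots in $\Fn$. Thus $\Fn\cap\Fb'=0$, which proves the claim.

Therefore $\nu(G,H)$ equals \eqref{open}. The open $H(F)$-orbits on $\CB(F)$ correspond to the open $H_0(F)$-orbits on the flag variety of $M$, with isomorphic stabilizers. By \cite[Definitions 4.2 and 4.5, Lemma 4.3]{Wan}, there are $d(M,H_0,F)$ of them, and each index in \eqref{open} is $c(M,H_0,F)$. This proves Theorem \ref{main coeff}(2).

\subsection{Stable characters}
Now $(G,H)$ is arbitrary and $\theta_\pi$ is stable. The formula in Theorem \ref{main coeff}(3) follows from Theorem \ref{main} once we prove absolute convergence, and this can be checked in each chart. If $Z_t/A$ is isotropic, a chart at $t$ does not meet the support. Otherwise (G1) reduces us to the following claim, applied to $(G_t,H_t)$.

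\emph{If $\mu$ is a combination of nilpotent orbital measures and $\hat\mu$ is stable, then $D^H(X)\nu(G_X,H_X)c_\mu(X)$ is integrable on $\CS(\Fg,\Fh)\cap\Omega_0$.}

We argue by induction on $\dim G$. The homogeneous components of $\hat\mu$ are stable, so we may assume that all orbits in $\mu$ have the same dimension $2m$. By induction, applied in charts, the function is integrable on $\Omega_0\setminus\Omega_1$. On the stratum through $X$, the quantities $D^H(X)$, $c_\mu(X)$ and $dX$ are homogeneous under $\varpi^2$, of degrees
$$\dim H-\dim H_X,\qquad\dim\CB_{G_X}-m,\qquad\dim Z_X-\dim Z.$$
Since $(G_X,H_X)$ is minimal, the total degree is $\dim\Fh^\flat-m$. If this is positive, the integrals over the sets $\Omega_k\setminus\Omega_{k+1}$ form a convergent geometric series. Otherwise $G$ is quasi-split, $(G,H)$ is minimal, and $\mu$ is a multiple of $\mu_0$. Then $c_\mu$ vanishes away from $0$ by \eqref{no torus}. This proves the claim and Theorem \ref{main coeff}.\qed

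\begin{proof}[Proof of Corollary \ref{cor sym}]
The pairs $(M_t,H_{0,t})$ are symmetric. A minimal symmetric pair has full little Weyl group \cite[Remark 4.8]{Wan}, so Theorem \ref{main coeff}(2) and (3) apply. For general linear groups over division algebras, stable conjugacy is the same as conjugacy.
\end{proof}

\section{The proof of Theorem \ref{main counter}}
\subsection{The pair $(\SL_3,\SO_3)$}
Let $p$ be odd, and let $\mathfrak o$ be the ring of integers of $F$. Let $H=\SO(Q)$ with $Q=x_1^2+x_2^2+x_3^2$, which is isotropic. The following computation is an elementary relative of the results of Hakim and Lansky \cite{HL} for $\GL_n$.

Let $\tilde\rho$ be an irreducible cuspidal representation of $\GL_3(\mathbb F_q)$. By Green \cite{Gr}, its character is $(q-1)(q^2-1)$ at the identity and $1$ at regular unipotent elements. It vanishes at non-unipotent elements that have $1$ as an eigenvalue. The group $\SO_3(\mathbb F_q)$ has order $q(q^2-1)$. It has $q^2-1$ nontrivial unipotent elements, and all are regular in $\GL_3$. So the space of $\SO_3(\mathbb F_q)$-fixed vectors in $\tilde\rho$ has dimension $1$.

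Let $\rho$ be an irreducible constituent of $\tilde\rho|_{\SL_3(\mathbb F_q)}$ with a nonzero fixed vector. Let $\pi$ be the representation of $\SL_3(F)$ compactly induced from the inflation of $\rho$ to $\SL_3(\mathfrak o)$. It is irreducible and supercuspidal \cite[Proposition 6.6]{MP}. By Mackey theory, $m(\pi,1)\geq1$.

Let $\pi'$ be the conjugate of $\pi$ by $g=\mathrm{diag}(\varpi,1,1)$. We claim that $m(\pi',1)=0$. By Mackey theory and cuspidality, it suffices to prove the following for every lattice $L$ in $\SL_3(F)g\,\mathfrak o^3$: the image in $\SL(L/\varpi L)$ of the stabilizer of $L$ in $H(F)$ contains the unipotent radical of a proper parabolic subgroup.

Choose an orthogonal basis of $L$. The valuations of $Q$ on this basis add up to $2$, so they are not all equal. Write $L=L_1\oplus L_2$, where $L_1$ is spanned by the basis vectors of smallest valuation. For $u\in\Hom(L_1,L_2)$, the adjoint $u^*$ maps $L_2$ into $\varpi L_1$. Put $X=u-u^*$. Then $(1+X/2)(1-X/2)^{-1}$ lies in $H(F)$, preserves $L$, and reduces to $1+u$ modulo $\varpi$. This proves the claim.

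We now compare the two geometric multiplicities. A semisimple $t\ne1$ in $H(F)$ has $1$ as a simple eigenvalue. Let $z_t$ act by $\varpi$ on that eigenline, and trivially on its orthogonal complement. Then $z_t$ centralizes $G_t$, and $g\in\SL_3(F)z_t$. So $\theta_\pi$ and $\theta_{\pi'}$ agree on $G_t(F)$, and they have the same germs at $t$. The two integrands can therefore differ only at $t=1$, and, whatever regularization is used,
\begin{equation}\label{difference}
m_{geom}(\pi,1)-m_{geom}(\pi',1)=\frac{d(G,H,F)}{c(G,H,F)\,|\CN|}\sum_{\CO\in\CN}\big(c_{\pi,\CO}(1)-c_{\pi',\CO}(1)\big),
\end{equation}
where $\CN=\CN(G,H,1)$.

By \cite[Definition 5.6]{Wan}, a regular orbit $\CO$ lies in $\CN$ if almost every null class associated to $\CO$ meets $\Fh^\perp$. The elliptic maximal tori of $H$ belong to Wan's set $\mathcal T(G,H)^\circ$, and they give the Levi subgroup $\GL_2$. So by \cite[Definitions 3.6--3.8]{Wan}, the null classes are the split regular classes. Each of these contains a diagonal matrix, which lies in $\Fh^\perp$. Hence $\CN$ consists of all regular nilpotent orbits. Since $g$ permutes these orbits, \eqref{difference} vanishes. Thus Conjectures 6.4(1) and 6.5 fail.

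Suppose that $q\equiv2\pmod3$, and let $\CN$ be any nonempty set of regular nilpotent orbits. There are three such orbits, and $g$ permutes them cyclically. Each $c_{\pi,\CO}(1)$ is the dimension of a space of Whittaker functionals \cite{MW}, so it is $0$ or $1$. Hence the sum in \eqref{difference} is $0$ or $\pm1$.

On the other hand, $c(G,H,F)=4$. By Witt's theorem, $d(G,H,F)$ is the number of pairs of square classes $(a,b)$ for which $ax^2+by^2+abz^2$ is isotropic. This means that the Hilbert symbol $(-a,-b)$ is $1$, so $d(G,H,F)=10$. The right side of \eqref{difference} is thus $0$ or $\pm5/(2|\CN|)$. It cannot equal the positive integer $m(\pi,1)-m(\pi',1)$. This proves Theorem \ref{main counter}(1).

\subsection{The pair $(\mathrm U_3,\mathrm{SU}_2)$}
Let $V=V_2\oplus V_1$ be a hermitian space, with $V_2$ an anisotropic plane and $V_1$ a line. Put $G=\mathrm U(V)$, which is quasi-split, and $H=\mathrm{SU}(V_2)$. The group $H(F)$ is compact, so the pair is strongly tempered. Fix a basis vector $v_1$ of $V_1$. Every isotropic line is spanned by a unique vector $v+v_1$, where $v\in V_2$ has a prescribed nonzero norm. So $H(F)$ acts simply transitively on $\CB(F)$. It follows that $m(\pi,1)=\EP(\pi,1)=1$ for every principal series $\pi$.

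An element $t\neq\pm1$ of $H(F)$ has an anisotropic torus as its centralizer in $G$, so $\theta_\pi(t)=0$. For $t=-1$ the centralizer is not quasi-split. So only $t=1$ contributes to $m_{geom}$. There is one regular nilpotent orbit, and its germ is $1$. It lies in $\CN(G,H,1)$, because the null classes are those meeting $\Ft_0$, and almost all of them meet $\Fh^\perp$ by \eqref{open}.

Over $\bar F$ the pair is $(\GL_3,\SL_2)$. The invariants of $\SL_2$ on $\Fh^\perp$ form a polynomial ring with generators of degrees $1,1,2$, so the little Weyl group has order $2$. Therefore $d(G,H,F)=|W_G|/2=3$ and $c(G,H,F)=1$, and $m_{geom}(\pi,1)=3$. Thus Conjectures 6.4(2), 6.4(3) and 6.5 fail. This proves Theorem \ref{main counter}(2).\qed

\end{document}
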